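\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[colorlinks=true]{hyperref}
\hypersetup{allcolors=[rgb]{0.1,0.1,0.4}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{maintheorem}{Theorem}

\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\Nv}{\mathrm{N}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Cati}{\mathrm{Cat}_\infty}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cst}[1]{\underline{#1}}
\newcommand{\io}{(\infty,1)}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
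\DeclareMathOperator{\sd}{sd}

\begin{document}

\title[Elementary axioms for $\io$-categories]{An elementary characterization of the $2$-category of $\io$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Much of the theory of $\io$-categories, including the notion of two-sided cartesian fibration, can be expressed in an ordinary $2$-category, the homotopy $2$-category of Joyal and Riehl--Verity. We show that this $2$-category can itself be axiomatized without reference to higher structure. We list eight first-order axioms and prove that a locally small $2$-category with small coproducts satisfies them if and only if it is biequivalent to the homotopy $2$-category of $\io$-categories.

Ordinary categories satisfy seven of the axioms. The eighth is a weak form of directed univalence: every left fibration is a pullback of one whose transport reflects isomorphisms.

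The hypotheses involve no simplicial enrichment, model structure, ambient $\io$-category, or type theory. All higher coherences are reconstructed from the $2$-cells. The result is an analogue for $\io$-categories of Lawvere's characterization of the category of sets.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Synthetic approaches to higher categories}

\subsubsection{The homotopy $2$-category}

Small quasi-categories, functors, and homotopy classes of natural transformations form a strict $2$-category $\Q$. It goes back to Joyal, and Riehl--Verity~\cite{RV2cat,RV} have shown that it is enough for defining adjunctions, limits, co-/cartesian fibrations, and modules, and for proving many of their properties. Pullbacks and comma objects have only \emph{weak} universal properties in $\Q$: the expected $2$-cells into them exist, but are not unique. In the work of Riehl--Verity these properties are deduced from an underlying \emph{$\infty$-cosmos}, which is by definition enriched in quasi-categories.

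\subsubsection{Simplicial type theory}

Riehl--Shulman~\cite{RS} instead add a directed interval to homotopy type theory. In this setting, Buchholtz--Weinberger~\cite{BW} have treated co-/cartesian fibrations, and Weinberger~\cite{Wei} the two-sided ones. The latter work obtains characterization theorems, closure properties, and a Yoneda Lemma from a small stock of notions: arrow types, commas, and adjoints. It ends by noting that a more conceptual account needs universes of spaces and of categories. These have since been constructed in extensions of the type theory~\cite{GWB1,GWB2}. Here the infinite tower of higher cells is supplied by the identity types.

\subsection{Elementary axioms}

Thus both approaches take higher structure as an input, and in both the theorems of $\io$-category theory are recovered one at a time. This raises two questions. Can one do without the higher input, and argue from axioms about objects, morphisms, and $2$-cells only? And is there a finite list of such axioms that leaves nothing out?

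For sets, the model for an answer is Lawvere's theorem~\cite{LawSets}: finitely many first-order axioms, together with local smallness and completeness, determine the category of sets up to equivalence. For higher categories there is reason for doubt. Weak limits are not functorial, and $\Q$ identifies any two homotopies that are themselves homotopic. In the stable setting, the axioms of a triangulated category are known not to guarantee any underlying homotopy theory~\cite{MSS}. Nevertheless, both questions have a positive answer.

\begin{maintheorem}[Theorem~\ref{thm:main}]
A locally small $2$-category with small coproducts is biequivalent to $\Q$ if and only if it satisfies the eight first-order axioms of Definition~\ref{def:axioms}.
\end{maintheorem}

Seven of the axioms state familiar facts of category theory. There are functor objects, weak pullbacks, an interval, and full images. Functors can be glued along two sieves. Localizations exist and are stable under pullback along left and right fibrations. Essentially surjective functors that are weak equivalences on hom-spaces are equivalences.

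\subsection{Univalence}

These seven axioms also hold for ordinary categories. The distinction is made by the eighth. Call a left fibration $q: S_\bullet \to S$ \emph{univalent} if an arrow of $S$ is invertible as soon as it acts invertibly on the fibers. The axiom says that every left fibration $p$ is a weak pullback of a univalent one:
\[\begin{tikzcd}
E \ar[r] \ar[d,"p"'] & S_\bullet \ar[d,"q"] \\
B \ar[r] & S
\end{tikzcd}\]
We do not ask that the classifying morphism be unique, nor that all maps between fibers come from arrows of $S$. For ordinary categories, the Hopf fibration provides a counterexample (Example~\ref{ex:cat}).

Univalence enters the proof once. For a $2$-category $\K$ satisfying the other axioms we construct a realization $\Psi$ of $\io$-categories in $\K$, with a conservative right adjoint $\Phi$. The unit $\eta_X: X \to \Phi\Psi X$ is always essentially surjective. Univalence lets us identify the action of $\eta_X$ on a mapping space $Z$ with $\eta_Z$. Surjectivity then propagates through all dimensions, so $\eta_X$ is an equivalence.

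\subsection{Structure of the paper}

Section~\ref{sec:guide} collects the $2$-categorical language and the facts about $\io$-categories that we cite. Section~\ref{sec:axioms} states the axioms, discusses examples, and shows that every model contains the posets. In Section~\ref{sec:real} we construct the realization and prove its closure properties. Its right adjoint is the subject of Section~\ref{sec:nerve}, and the characterization theorem is proved in Section~\ref{sec:char}. Section~\ref{sec:two-sided} briefly returns to two-sided fibrations. Two technical tools are deferred to the Appendix: Brown representability for groupoid-valued functors, and the recovery of non-invertible $2$-cells from exponentials.

\subsection{Contribution}

The central result is Theorem~\ref{thm:main}. To our knowledge, it is the first axiomatic characterization of the totality of $\io$-categories whose hypotheses concern only an ordinary $2$-category. It shows that the $2$-categorical method can be made self-contained: every property of $\Q$ that is invariant under biequivalence is a consequence of the eight axioms and the two size conditions. As in Lawvere's theorem, the size conditions are not first-order, and by the L\"owenheim--Skolem theorem some such condition is unavoidable.

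\subsection{Related work}

Elementary axioms for ordinary categories were proposed by Lawvere~\cite{LawCat} and, in $2$-categorical form, by Hughes--Miranda~\cite{HM}. The unicity theorems of To\"en~\cite{Toen} and Barwick--Schommer-Pries~\cite{BSP} characterize the theory of $\io$-categories among model categories or $\io$-categories, so they assume the coherences that we reconstruct. The axiomatic project of Cisinski--Cnossen--Nguyen--Walde~\cite{CCNW} uses principles related to several of ours, with isomorphisms of all dimensions among its primitives. For directed univalence in its usual, stronger form see~\cite{GWB1,GWB2,CRS}.

The idea of recovering a homotopy theory from categories of diagrams underlies the derivators of Grothendieck and Heller~\cite{Heller}. The closest precedents for Sections~\ref{sec:real} and~\ref{sec:nerve} are the works of Arlin~\cite{Arlin} and Kaledin~\cite{Kaledin}. They use Brown representability to describe individual $\io$-categories by their diagram categories, indexed by posets in Kaledin's case. The form of Brown's theorem in Appendix~\ref{app:brown} is not new, cf.~\cite{Arlin,NRS}. In our situation the diagram categories and their gluing properties must first be derived from elementary axioms, and we must then show that $\K$ contains all $\io$-categories and all functors between them. This last step adapts the encode--decode method of Licata--Shulman~\cite{LS}.

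\section{Category theory with weak limits: A short guide}\label{sec:guide}

\subsection{Conventions}

We assume the axiom of choice, and ``small'' refers to a fixed Grothendieck universe containing $\mathbb N$. A $2$-category $\K$ is \emph{locally small} if its hom-categories are essentially small. Products, coproducts, and exponentials are bicategorical: their universal properties are equivalences of hom-categories. A \emph{square} in $\K$ commutes up to a specified invertible $2$-cell.

We write $\K^{\cong}$ for the $(2,1)$-category obtained by discarding the non-invertible $2$-cells, and regard $(2,1)$-categories as $\io$-categories. The $\io$-category of small $\io$-categories is denoted by $\Cati$. Hence $\Q^{\cong}(X,Y)$ is the fundamental groupoid $\Pi_1\Map(X,Y)$, and every functor from $\Cati$ to a $(2,1)$-category factors uniquely through $\Q^{\cong}$.

\subsection{Weak pullbacks and pushouts}

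\begin{definition}[Weak pullbacks, {cf.~\cite[Chapter~3]{RV}}]
A functor is \emph{smothering} if it is essentially surjective, full, and conservative.\footnote{Riehl--Verity require surjectivity on objects. We use the variant that is invariant under equivalence.} A square with vertex $P$ over a cospan $A \to C \leftarrow B$ is a \emph{weak pullback} if for all $X$ the functor
\[ \K(X,P) \longrightarrow \K(X,A) \times^{\cong}_{\K(X,C)} \K(X,B) \]
to the iso-comma category is smothering. \emph{Weak pushouts} are defined dually.
\end{definition}

A weak pullback or pushout in $\K$ is also one in $\K^{\cong}$, and both notions are invariant under pseudonatural equivalence of squares.

\begin{lemma}[Uniqueness of weak limits and colimits]\label{lem:unique}
Every cone over a cospan factors through any weak pullback. If the cone is itself a weak pullback, the factorization is an equivalence. The dual holds for weak pushouts. In particular, a pseudonatural transformation between weak pushout squares that is an equivalence on the spans is an equivalence at the fourth corner.
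\end{lemma}

\begin{proof}
Smothering functors are bijective on isomorphism classes. So a weak pullback represents the functor of isomorphism classes of cones, on the ordinary category whose morphisms are the isomorphism classes of morphisms of $\K$. The isomorphisms of that category are the equivalences.
\end{proof}

\subsection{Elements, full inclusions, and localizations}

Let $\K$ have a terminal object $1$, and put $\h A := \K(1,A)$. The objects of $\h A$ are the \emph{elements} of $A$, and its morphisms are the \emph{arrows} of $A$. The \emph{components} of a $2$-cell are its whiskerings with elements. A morphism $f$ is \emph{surjective} if $\h f$ is essentially surjective. For an element $a$ we denote by $\cst{a}: X \to 1 \to A$ the constant morphism. We call $a$ \emph{terminal} if $\cst{a}$ is terminal in $\K(X,A)$ for all $X$, and dually for \emph{initial}.

\begin{definition}[Full inclusions and sieves]
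A morphism $m: U \to A$ is a \emph{full inclusion} if each $\K(X,U) \to \K(X,A)$ is fully faithful, with essential image the morphisms that send all elements of $X$ into the essential image of $\h m$. It is a \emph{sieve} if this image contains the source of every arrow whose target it contains. \emph{Cosieves} are defined dually.
\end{definition}

A full inclusion is determined up to equivalence by its elements. If $U \to B$ is one, and $U' \to A$ is one whose elements are those sent into $U$ by $f: A \to B$, then the resulting square is a weak pullback. Indeed, the comparison functors are equivalences.

\begin{definition}[Localizations]
A morphism $\ell: A \to L$ is a \emph{localization at} a class $W$ of arrows if each $\K(L,Z) \to \K(A,Z)$ is fully faithful, with essential image the morphisms that invert $W$. It is a \emph{localization} if this holds for some $W$, or equivalently for the class of all arrows inverted by $\ell$.
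\end{definition}

\begin{lemma}[Formal properties]\label{lem:formal}
\leavevmode
\begin{enumerate}
\item\label{it:term} An element $t$ of $A$ is terminal if and only if there is a $2$-cell $\theta: \id_A \Rightarrow \cst{t}$ whose component at $t$ is invertible. Dually for initial elements.
\item Localizations preserve terminal and initial elements.
\item If $\ell$ and $k\ell$ are localizations, so is $k$.
\item\label{it:gpd-loc} If all arrows of $A$ are invertible, every localization of $A$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Necessity is clear. Given $\theta$, we may compose with an automorphism of $t$ and assume that $\theta t$ is the identity. For $f: X \to A$, the interchange law then shows that every $2$-cell $f \Rightarrow \cst{t}$ equals $\theta f$.

(2) By full faithfulness, $\ell\theta$ descends to a $2$-cell $\id_L \Rightarrow \cst{\ell t}$, and (1) applies.

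(3) Precomposition with $k$ is fully faithful by cancelation. Its essential image consists of the morphisms inverting $\ell w$ for every arrow $w$ inverted by $k\ell$.

(4) In this case each $\K(L,Z) \to \K(A,Z)$ is an equivalence.
\end{proof}

\subsection{Facts about \texorpdfstring{$\io$}{(∞,1)}-categories}

Besides the basic theory~\cite{HTT,Cis} we use the following results. Left and right fibrations are understood in the sense that is invariant under equivalence.

\begin{enumerate}
\item[(F1)] $\Cati$ is the localization of simplicial sets at the Joyal equivalences. Coproducts, finite products, and pushouts along monomorphisms of simplicial sets compute the corresponding constructions in $\Cati$. The functor $X \mapsto \Map(\Delta^\bullet,X)$ to simplicial spaces is fully faithful~\cite{JT,Cis}.
\item[(F2)] The functor $\h(X^{\Delta^1}) \to \Fun([1],\h X)$ is smothering, and so is the functor from the homotopy category of a pullback in $\Cati$ to the iso-comma of the homotopy categories~\cite[Section~3.1]{RV}.
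\item[(F3)] The localization of $X$ at a set $W$ of arrows is the pushout of $\coprod_W \Delta^1 \to \coprod_W \Delta^0$ along the map to $X$. Every small $\io$-category is a localization of a poset~\cite{BK}, \cite[Section~6.3]{Ker}.
\item[(F4)] A functor $p: Y \to X$ is a left fibration if and only if $Y^{\Delta^1} \to Y \times_X X^{\Delta^1}$ is an equivalence, if and only if the space of lifts of any arrow with any prescribed source is contractible. Left fibrations are conservative and are classified by functors to spaces. A left fibration is also a right fibration exactly if all its transport maps are equivalences. If $Y$ has an initial object $y$, then $Y \simeq X_{py/}$ over $X$~\cite{HTT,Cis}.
\item[(F5)] Pullback along a left or right fibration preserves colimits~\cite{AF}.
\item[(F6)] If $\alpha: \id \Rightarrow R$ is a natural transformation of endofunctors with $R\alpha$ and $\alpha R$ invertible, then $\alpha$ exhibits $R$ as a reflection onto its essential image~\cite[Proposition~5.2.7.4]{HTT}.
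\end{enumerate}

By (F2), pullbacks and pushouts in $\Cati$ are weak pullbacks and pushouts in $\Q$. Conversely, by Lemma~\ref{lem:unique}, a weak pullback in $\Q^{\cong}$ is a pullback in $\Cati$, for any choice of natural isomorphism representing its $2$-cell.

\section{The axioms}\label{sec:axioms}

\subsection{Definition and examples}

Let $\K$ be a cartesian closed $2$-category.

\begin{definition}[Interval]\label{def:interval}
An \emph{interval} is an object $\I$ with $\h\I \simeq [1] = \{0<1\}$ such that, for all $A$:
\begin{enumerate}
\item the functor $\K(\I,A) \to \Fun([1],\h A)$ is smothering;
\item the functor $\K(A,\I) \to \Fun(\h A,[1])$ is fully faithful;
\item for every $f: X \to A$ there is a morphism $A \to \I$ with value $1$ at exactly those elements that receive an arrow from some $fx$.
\end{enumerate}
\end{definition}

\begin{definition}[Fibrations and Dwyer--Kan equivalences]
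Fix an interval $\I$.
\begin{enumerate}
\item A morphism $p: E \to B$ is a \emph{left fibration} if the square
\[\begin{tikzcd}
E^\I \ar[r,"\ev_0"] \ar[d,"p^\I"'] & E \ar[d,"p"] \\
B^\I \ar[r,"\ev_0"'] & B
\end{tikzcd}\]
is a weak pullback. \emph{Right fibrations} are defined using $\ev_1$.
\item A left fibration $q: S_\bullet \to S$ is \emph{univalent} if every $u: \I \to S$ along which $q$ weakly pulls back to a right fibration has an invertible underlying arrow.
\item An object is \emph{posetal} if it admits a full inclusion into some $\I^X$.
\item A morphism $f: A \to B$ is a \emph{Dwyer--Kan equivalence} if it is surjective and, for all elements $x,y$ of $A$ and every posetal $P$ having an element, it induces a bijection from the $2$-cells $\cst{x} \Rightarrow \cst{y}$ in $\K(P,A)$ to the $2$-cells $\cst{fx} \Rightarrow \cst{fy}$ in $\K(P,B)$.
\end{enumerate}
\end{definition}

\begin{definition}[The axioms]\label{def:axioms}
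We consider the following conditions on a $2$-category.
\begin{description}
\item[(A1) Functor objects] Finite products and exponentials exist.
\item[(A2) Pullbacks] Every cospan has a weak pullback.
\item[(A3) Arrows] There is an interval $\I$, to which the remaining axioms refer.
\item[(A4) Images] For any two morphisms into $A$ there is a full inclusion into $A$ whose elements are those in the essential image of at least one of them.
\item[(A5) Gluing] A weak pullback of two jointly surjective sieves is a weak pushout.
\item[(A6) Localization] For every $2$-cell between morphisms into $A$ there is a localization of $A$ at its components. A weak pullback of a localization along a left or right fibration is a localization.
\item[(A7) Whitehead] Every Dwyer--Kan equivalence is an equivalence.
\item[(A8) Univalence] Every left fibration is a weak pullback of a univalent one.
\end{description}
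A \emph{model} is a locally small $2$-category with small coproducts satisfying (A1)--(A8).
\end{definition}

When the definitions are unfolded, all quantifiers in (A1)--(A8) range over objects, morphisms, and $2$-cells. So their conjunction is a single first-order sentence. It is invariant under biequivalence.

\begin{proposition}[The standard model]\label{prop:standard}
The $2$-category $\Q$ is a model.
\end{proposition}

\begin{proof}
The size conditions and (A1) are clear. Axioms (A2) and (A3), with $\I = \Delta^1$, follow from (F2) and the equivalence $\Fun(A,\Delta^1) \simeq \Fun(\h A,[1])$. Full subcategories give (A4).

If two sieves contain all objects of a quasi-category, they contain all simplices, because a simplex lies in every sieve containing its last vertex. So we have a pushout of simplicial sets along monomorphisms, and (A5) follows.

The localizations in $\Q$ are those of $\Cati$. Pull back the pushout of (F3) along a left or right fibration $E \to X[W^{-1}]$. By (F5), the map $X \times_{X[W^{-1}]} E \to E$ is a pushout of a coproduct of projections $\Delta^1 \times E_w \to E_w$, where the $E_w$ are fibers. Hence it is a localization, which gives (A6).

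The posetal objects are the posets. For a poset $P$, the $2$-cells $\cst x \Rightarrow \cst y$ are the homotopy classes of maps from its classifying space $|P|$ to $\Map_A(x,y)$. Every space is of the form $|P|$, so a Dwyer--Kan equivalence is fully faithful by the Yoneda Lemma. This proves (A7).

For (A8), let $p$ be classified by a functor $F$ to spaces, and restrict the universal left fibration to the full subcategory spanned by the values of $F$.
\end{proof}

\begin{example}[Ordinary categories]\label{ex:cat}
The $2$-category $\Cat$ of small ordinary categories satisfies (A1)--(A7). Only the stability of localizations needs comment. An ordinary localization $A \to L$ factors through the $\io$-categorical one, $L_\infty$. The functor $L_\infty \to L$ is essentially surjective and has connected fibers on mapping spaces, and these properties are stable under pullback. So for a left or right fibration $E \to L$ we have $E \simeq \h(L_\infty \times_L E)$, and stability follows from Proposition~\ref{prop:standard}.

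Univalence fails. Let $B$ be a poset with $|B| \simeq S^2$, and pull back the Hopf fibration along $B \to |B|$. This is a left and right fibration of ordinary categories, since its fibers are $1$-types. Suppose it were a pullback of a univalent left fibration in $\Cat$, along $f: B \to S$. Then $f$ would invert all arrows, and hence be isomorphic to a constant functor because $B$ is simply connected. The Hopf fibration would be trivial.
\end{example}

\subsection{First consequences}

From here until Theorem~\ref{thm:main} we fix a model $\K$. Axiom (A8) is used only in Proposition~\ref{prop:homs}.

\begin{lemma}[Comprehension]\label{lem:compr}
\leavevmode
\begin{enumerate}
\item The injections into a small coproduct are jointly surjective.
\item Every set of elements of $A$ spans a full inclusion, and $A$ has a localization at every set of arrows.
\item The functor $\K(A,\I) \to \Fun(\h A,[1])$ is an equivalence.
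\item Localizations are surjective.
\item\label{it:sieve-loc} The restriction of a localization over a sieve or cosieve is a localization.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $z$ be an element of $C = \coprod_i A_i$. The morphism $C \to \I$ that Definition~\ref{def:interval}(3) associates to $z$ is not isomorphic to $\cst 0$. So it takes the value $1$ on some summand $A_i$, i.e., there is an arrow from $z$ to an element coming from $A_i$. Write $C = A_i \amalg C'$. The full inclusion that (A4) associates to the two injections has a section, so $z$ comes from $A_i$ or from $C'$. The morphism $C \to \I$ given by $\cst 0$ on $A_i$ and $\cst 1$ on $C'$ excludes the second case.

(2), (3) By (1), a set of elements is the essential image of a morphism out of a coproduct of copies of $1$, and a set of arrows is, up to isomorphism, the set of components of a $2$-cell. Apply (A4), (A6), and (A3).

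(4) A localization $A \to L$ at $W$ factors through its image $U$, and $A \to U$ still inverts $W$. Hence $U \to L$ has a section.

(5) Let $U \to L$ be a sieve. A morphism $X \times \I \to L$ factors through $U$ if and only if its restriction to the endpoint $1$ does. So $U \to L$ is a right fibration, the comparison functors being equivalences. Dually, cosieves are left fibrations. Apply (A6).
\end{proof}

\begin{lemma}[Pointwise invertibility]\label{lem:pointwise}
The constant map $c: A \to A^\I$ is the full inclusion on those $\I \to A$ whose underlying arrow is invertible. A $2$-cell is invertible if all its components are.
\end{lemma}

\begin{proof}
By Definition~\ref{def:interval}(2), $\I \to 1$ is left adjoint to the endpoint $1$, with invertible counit. Hence each $\K(X,c)$ is fully faithful. The map from $A$ to the image of $c$ is then a Dwyer--Kan equivalence, so $c$ is a full inclusion. Its elements are as claimed by Definition~\ref{def:interval}(1).

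By the same condition for $A^X$, a $2$-cell $\alpha$ between morphisms $X \to A$ is isomorphic, as an arrow of $\K(X,A)$, to the one underlying some $X \to A^\I$. If the components of $\alpha$ are invertible, this morphism factors through $c$, so $\alpha$ is invertible.
\end{proof}

\begin{proposition}[Posets in a model]\label{prop:posets}
For every small poset $Q$ there is an object $\overline Q$ with $\h\overline Q \simeq Q$ such that $\K(A,\overline Q) \to \Fun(\h A,Q)$ is an equivalence for all $A$. These are exactly the posetal objects. The assignment $Q \mapsto \overline Q$ preserves finite products and small coproducts.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:compr}(3), $\K(A,\I^X) \simeq \Fun(\h A,\Fun(\h X,[1]))$. So $\I^X$ has the stated property with respect to the poset $\Fun(\h X,[1])$, and the property passes to full inclusions. For $X = \coprod_Q 1$ we get the power set of $Q$, which contains $Q$ as a full subposet. Preservation of products is immediate.

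Note next that an object $Z$ without elements is initial, since $0 \to Z$ is a Dwyer--Kan equivalence. Now let $Q_i$ be nonempty posets, and consider
\[ k: C := \textstyle\coprod_i \overline{Q_i} \longrightarrow \overline{\coprod_i Q_i}. \]
Let $U$ be the image of the $i$-th injection and $U'$ the full inclusion spanned by the other summands. Using $k$ we see that these are disjoint sieves, so their intersection is initial. By (A5), there is $r: C \to U$ which is the identity on $U$ and constant on $U'$, at an element coming from $\overline{Q_i}$. The morphism $r$ factors through $\overline{Q_i} \to U$, since it does so on each summand. Hence $\overline{Q_i} \to U$ has a section. It also has a retraction, induced by $k$, so it is an equivalence. Thus the injections are full inclusions, and $k$ is a Dwyer--Kan equivalence.
\end{proof}

From now on we write $Q$ for $\overline Q$. In particular, $[1] = \I$. Parallel $2$-cells into a poset are equal, so this identification raises no coherence issues.

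\section{Realization and its closure properties}\label{sec:real}

Since weak colimits are not functorial, we cannot realize a simplicial set in $\K$ by gluing its simplices. We use localizations of posets instead. These have a strong universal property.

\subsection{Marked posets}

A \emph{marked poset} is a poset $P$ with a set of \emph{marked} relations $p \le p'$ that includes the identities. Subsets carry the induced marking. We write $L(P)$ for the localization of $P$ in $\K$ at the marked relations. This defines a functor from marked posets to $\K^{\cong}$, which preserves coproducts by Proposition~\ref{prop:posets}. We note two further properties.

\begin{enumerate}
\item[(L1)] An inequality $f \le g$ between maps of marked posets descends to a $2$-cell $Lf \Rightarrow Lg$. If all relations $f(p) \le g(p)$ are marked, it is invertible, by Lemmas~\ref{lem:compr}(4) and~\ref{lem:pointwise}.
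\item[(L2)] If $P$ is the union of two sieves $U$ and $V$, then $L(P)$ is a weak pushout of $L(U) \leftarrow L(U \cap V) \to L(V)$. Indeed, every relation lies in $U$ or in $V$, so the smothering functors given by (A5) restrict to the morphisms inverting the marked relations.
\end{enumerate}

For a monotone map $f: G \to Q$ we write $G_q$, $G_{\le q}$, and $G_{\ge q}$ for the preimages of $q$, of the elements below $q$, and of those above $q$.

\begin{lemma}[Recognizing posets]\label{lem:recog}
Let $G$ be a marked poset and $f: G \to Q$ a monotone surjection sending marked relations to identities. Suppose that every $g \in G$ is a terminal element of $L(G_{\le fg})$. Then $L(G) \to Q$ is an equivalence. The same holds if every $g$ is an initial element of $L(G_{\ge fg})$.
\end{lemma}

\begin{proof}
Let $q = fg$, and let $M \to L(G)$ be the sieve of elements lying over some $q' \le q$. By Lemma~\ref{lem:compr}(\ref{it:sieve-loc}), $G_{\le q} \to M$ is a localization. By Lemma~\ref{lem:formal}, so is $L(G_{\le q}) \to M$, and $g$ is terminal in $M$.

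Let $P$ have an element. In $\K(P,L(G))$ there is thus exactly one $2$-cell $\cst{g'} \Rightarrow \cst g$ if $fg' \le fg$, and clearly there is none otherwise. Since all elements of $L(G)$ come from $G$, the morphism $L(G) \to Q$ is a Dwyer--Kan equivalence. The second claim is dual.
\end{proof}

Recall that a monotone map $f: A \to P$ is a \emph{discrete fibration} if for all $p \le fa$ there is a unique $a|_p \le a$ over $p$.

\begin{proposition}[Gluing along trees]\label{prop:trees}
Consider a commutative square of marked posets
\[\begin{tikzcd}
A \ar[r,"v"] \ar[d,"u"'] & C \ar[d] \\
B \ar[r] & P
\end{tikzcd}\]
such that:
\begin{enumerate}
\item the maps from $A$, $B$, and $C$ to $P$ are discrete fibrations;
\item for all $p \in P$, the graph with vertices $B_p \amalg C_p$ and one edge from $ua$ to $va$ for each $a \in A_p$ is a (nonempty) tree;
\item every marked relation of $P$ is the image of one of $B$ or of $C$.
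\end{enumerate}
Then $L$ sends the square to a weak pushout.
\end{proposition}

\begin{proof}
Let $G$ be the set $A \amalg B \amalg C$, ordered by the given orders together with $a \le ua$ and $a \le va$. Call these new relations \emph{vertical}, and mark them in addition to the given marked relations. Then $G$ is the union of the sieves $A \cup B$ and $A \cup C$, with intersection $A$. By (L1), the retractions $A \cup B \to B$ and $A \cup C \to C$ given by $u$ and $v$ are inverted by $L$. So by (L2),
\begin{equation}\label{eq:cyl}
L(G) \text{ is a weak pushout of } L(B) \leftarrow L(A) \to L(C).
\end{equation}
These retractions and the evident map $G \to P$ form a map of squares. It therefore remains to see that $L(G) \to L(P)$ is an equivalence. By (3), it suffices to show that $G \to P$ is a localization at the vertical relations. So from now on we mark only these.

First fix $p \in P$, and apply~\eqref{eq:cyl} to the span of sets $B_p \leftarrow A_p \to C_p$. The iso-comma category of cocones on this span with vertex $Z$ is the category of functors from the fundamental groupoid of the graph to $\h Z$. By (2), it is equivalent to $\h Z$. So $1$ is also a weak pushout of the span, and $L(G_p) \simeq 1$ by Lemma~\ref{lem:unique}.

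By (1), the assignment $g \mapsto g|_p$, taken within $A$, $B$, or $C$, commutes with $u$ and $v$. It thus defines a retraction of marked posets $G_{\ge p} \to G_p$ with $g|_p \le g$. By (L1), we obtain a $2$-cell from a constant endomorphism of $L(G_{\ge p})$ to the identity, whose components at elements of $G_p$ are invertible. These elements are initial by Lemma~\ref{lem:formal}(\ref{it:term}), and Lemma~\ref{lem:recog} applies.
\end{proof}

\begin{example}[Telescopes]\label{ex:tel}
Let a marked poset $P$ be the union of sieves $P_0 \subseteq P_1 \subseteq \cdots$. Then $P$ is a cocone on the span
\[ \textstyle\coprod_{n \text{ even}} P_n \longleftarrow \coprod_n P_n \longrightarrow \coprod_{n \text{ odd}} P_n, \]
where the middle summand $P_n$ is included into the summands of index $n$ and $n+1$. All the graphs are half-lines, so $L$ sends this \emph{telescope square} to a weak pushout. In particular, if $L$ inverts each $P_n \to P_{n+1}$, it inverts $P_0 \to P$. To see this, compare with the constant chain by Lemma~\ref{lem:unique}.
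\end{example}

\subsection{Realization of simplicial sets}

\begin{definition}[Realization]
For a simplicial set $X$, let $\sd X$ be the poset of pairs $(F,\sigma)$, where $F \subseteq \mathbb N$ is finite and nonempty and $\sigma: \Delta^F \to X$ is any simplex, ordered by restriction.\footnote{This is larger than the usual subdivision. Labeling the vertices by natural numbers ensures that we obtain a poset for every $X$.} A relation $(F',\sigma') \le (F,\sigma)$ is marked if $\max F' = \max F$ or if $\sigma$ factors through a vertex. The \emph{realization} of $X$ is $\Psi X := L(\sd X)$.
\end{definition}

This is a functor from simplicial sets to $\K^{\cong}$. For a poset $Q$ with nerve $\Nv Q$, the last-vertex map $(F,\sigma) \mapsto \sigma(\max F)$ induces a morphism $\lambda: \Psi\Nv Q \to Q$, naturally in $Q$.

\begin{lemma}[Realization and colimits]\label{lem:colim}
The functor $\Psi$ preserves coproducts. It sends pushouts along monomorphisms, and telescope squares of chains of simplicial subsets, to weak pushouts.
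\end{lemma}

\begin{proof}
The functor $\sd$ preserves coproducts and unions, and sends every map to a discrete fibration. Telescopes are covered by Example~\ref{ex:tel}. For a pushout along a monomorphism, each graph in Proposition~\ref{prop:trees} is a single vertex or a star. Condition (3) holds because simplices of the pushout lift to one of the two legs, and constant simplices have constant lifts.
\end{proof}

\begin{lemma}[Finite posets]\label{lem:finite}
If $Q$ is a finite poset, $\lambda: \Psi\Nv Q \to Q$ is an equivalence.
\end{lemma}

\begin{proof}
We may assume $Q = \{q_0,\dots,q_n\}$, where $q_i \le q_j$ implies $i \le j$. For $m \ge 0$, let $G^m \subseteq \sd\Nv Q$ be the sieve of all $(F,\sigma)$ such that $\max F \le m+n$ and $\sigma(m+i) = q_i$ whenever $m+i \in F$, $i \geq 0$. Then $G^m \subseteq G^{m+n+1}$, and the $G^{k(n+1)}$ exhaust $\sd\Nv Q$. By Example~\ref{ex:tel}, it suffices to show that each $L(G^m) \to Q$ is an equivalence. We use Lemma~\ref{lem:recog}.

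Let $q = q_j$ and $t = (\{m+j\},q)$. Every $(F,\sigma) \in G^m_{\le q}$ has $\max F \le m+j$. So we can extend $\sigma$ to $F \cup \{m+j\}$ with value $q$ at $m+j$. This defines an endomorphism $s$ of the marked poset $G^m_{\le q}$ with $g \le s(g) \ge t$, where the second relation is marked. By (L1) we get a $2$-cell $\id \Rightarrow \cst t$ that is invertible at $t$. So $t$ is terminal in $L(G^m_{\le q})$.

Finally, any $(F,\sigma)$ over $q$ is isomorphic to $t$ in $L(G^m_{\le q})$. Indeed, for $k = \max F$ we have the marked relations
\[ (F,\sigma) \ge (\{k\},q) \le (\{k,m+j\},\mathrm{const}_q) \ge t. \qedhere \]
\end{proof}

In particular, $\Psi\Delta^n \simeq [n]$. So the vertices and edges of $X$ determine elements and arrows of $\Psi X$. Every element of $\Psi X$ is isomorphic to a vertex, namely $(F,\sigma)$ to $\sigma(\max F)$.

\begin{proposition}[Realization and products]\label{prop:prod}
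The functor $\Psi$ preserves finite products.
\end{proposition}

\begin{proof}
We already know $\Psi\Delta^0 \simeq 1$. Fix $Y$. By cartesian closedness, $- \times \Psi Y$ preserves coproducts and weak pushouts. So both $\Psi(- \times Y)$ and $\Psi(-) \times \Psi Y$ have the properties of Lemma~\ref{lem:colim}. By Lemma~\ref{lem:unique}, the class of $X$ for which $\Psi(X \times Y) \to \Psi X \times \Psi Y$ is an equivalence is closed under coproducts, pushouts along monomorphisms, and unions of countable chains. By skeletal induction we may assume $X = \Delta^m$, and by symmetry $Y = \Delta^n$. This case is Lemma~\ref{lem:finite} for $[m] \times [n]$.
\end{proof}

Consequently, a homotopy $X \times \Delta^1 \to Y$ from $f$ to $g$ yields a morphism $\Psi X \times \I \to \Psi Y$, and hence a $2$-cell $\Psi f \Rightarrow \Psi g$. Its component at a vertex $x$ is given by the edge $\{x\} \times \Delta^1 \to Y$.

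\begin{lemma}[Posets and spines]\label{lem:spine}
The morphism $\lambda: \Psi\Nv Q \to Q$ is an equivalence for every poset $Q$. Moreover, $\Psi$ inverts the inclusion of the spine $I_n = \Delta^{\{0,1\}} \cup \dots \cup \Delta^{\{n-1,n\}}$ into $\Delta^n$, where $I_0 = \Delta^0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:recog} for the last-vertex maps, it suffices to show that the vertex $q$ is terminal in $\Psi\Nv(Q_{\le q})$ and that the vertex $n$ is terminal in $\Psi I_n$, for all $q$ and $n$. The first claim follows from the homotopy between the identity of $\Nv(Q_{\le q})$ and the constant map at $q$.

For the second we use induction. The object $\Psi I_n$ is a weak pushout of $\Psi I_{n-1} \leftarrow 1 \to \I$. Call its legs $j$ and $k$, and let $e$ be the arrow from $n-1$ to $n$ given by $k$. We have a $2$-cell $k \Rightarrow \cst n$. The induction hypothesis and $e$ give a composite $2$-cell $j \Rightarrow \cst{n-1} \Rightarrow \cst n$. Both restrict to $e$ at the common vertex. By fullness of the comparison functor, they are the restrictions of a $2$-cell $\id \Rightarrow \cst n$, whose component at $n$ is invertible.
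\end{proof}

\subsection{Realization of \texorpdfstring{$\io$}{(∞,1)}-categories}

\begin{theorem}[Closure properties of the realization]\label{thm:real}
The functor $\Psi$ inverts the Joyal equivalences. The induced functor $\Psi: \Cati \to \K^{\cong}$ preserves small coproducts and finite products, and sends pushouts to weak pushouts in $\K$. It sends a localization at a set of arrows to a localization at the corresponding arrows. On posets it is the embedding of Proposition~\ref{prop:posets}.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:colim} and~\ref{lem:unique}, the monomorphisms inverted by $\Psi$ are closed under coproducts, pushouts, and countable composition.

We pass from spines to inner horns by the standard argument, cf.~\cite{JT}. For $\{0,n\} \subseteq J \subsetneq [n]$, let $\partial_J \subseteq \Delta^n$ be the union of the faces $\partial_i$ with $i \in J$. We show by induction on $n$ and $|J|$ that $\Psi$ inverts $\partial_J \subseteq \Delta^n$. For $J = \{0,n\}$, the inclusion $I_n \subseteq \partial_J$ is the map of pushouts
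\[ I_{n-1} \amalg_{I_{n-2}} I_{n-1} \longrightarrow \Delta^{n-1} \amalg_{\Delta^{n-2}} \Delta^{n-1}. \]
It is inverted by Lemmas~\ref{lem:spine} and~\ref{lem:unique}, and the claim follows by two-out-of-three. Otherwise, write $J = J' \amalg \{i\}$ with $0<i<n$. Then $\partial_{J'} \subseteq \partial_J$ is a pushout of $\partial_{J'} \cap \partial_i \subseteq \partial_i$, which is an inclusion of the same kind in dimension $n-1$. Two-out-of-three completes the induction.

The inner horns are among the $\partial_J$. So $\Psi$ inverts the functorial replacement of a simplicial set by a quasi-category given by the small object argument. It remains to treat equivalences between quasi-categories. An invertible edge of a quasi-category $Y$ gives an invertible arrow of $\Psi Y$, as one sees by realizing the $2$-simplices that witness its inverse. By Lemma~\ref{lem:pointwise}, natural isomorphisms therefore give invertible $2$-cells, so $\Psi$ preserves equivalences.

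The assertions on coproducts, products, pushouts, and posets now follow from (F1) and the preceding results. By (F3), $\Psi(X[W^{-1}])$ is a weak pushout of $\Psi X \leftarrow \coprod_W \I \to \coprod_W 1$. By Lemma~\ref{lem:pointwise}, the iso-comma category of cocones on this span with vertex $Z$ is equivalent to the full subcategory of $\K(\Psi X,Z)$ on the morphisms inverting $W$. So the localization of $\Psi X$ at $W$ is another weak pushout, and Lemma~\ref{lem:unique} applies.
\end{proof}

\section{The underlying \texorpdfstring{$\io$}{(∞,1)}-category of an object}\label{sec:nerve}

By Theorem~\ref{thm:real}, each functor $\K^{\cong}(\Psi -,A)$ satisfies the hypotheses of Theorem~\ref{thm:brown}. So it is representable on $\Q^{\cong}$, and we obtain an adjunction of $(2,1)$-categories
\[ \Psi: \Q^{\cong} \rightleftarrows \K^{\cong} : \Phi, \qquad \Pi_1\Map(X,\Phi A) \simeq \K^{\cong}(\Psi X,A). \]
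We put $T := \Phi\Psi$ and denote the unit by $\eta_X: X \to TX$.

\begin{proposition}[Properties of the right adjoint]\label{prop:phi}
\leavevmode
\begin{enumerate}
\item There are natural equivalences $\Phi(A^{\Psi X}) \simeq \Fun(X,\Phi A)$.
\item\label{it:h} There are natural equivalences $\h\Phi A \simeq \h A$.
\item\label{it:cons} The functor $\Phi$ reflects equivalences.
\item It preserves and reflects weak pullbacks, left fibrations, and right fibrations.
\item\label{it:init} A $2$-cell $f \Rightarrow g$ gives rise to a natural transformation $\Phi f \Rightarrow \Phi g$, and $\Phi$ sends initial elements to initial objects.
\item\label{it:unit} The unit $\eta_X$ is essentially surjective. It is an equivalence if $X$ is a poset.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) This follows by adjunction, since $\Psi$ preserves products.

(2) The maps $\Map(\Delta^n,X) \to \K^{\cong}([n],\Psi X) \to \Fun([n],\h\Psi X)^{\cong}$ define, by (F1), a functor $X \to \h\Psi X$ natural in $X$. Composing with the counit gives a natural functor $\varepsilon: \h\Phi A \to \h A$. On maximal subgroupoids it is the adjunction equivalence for $\Delta^0$. Now consider
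\[ \Pi_1\Map(\Delta^1,\Phi A) \longrightarrow \Fun([1],\h\Phi A)^{\cong} \longrightarrow \Fun([1],\h A)^{\cong}. \]
The first functor is essentially surjective. The composite is smothering, by the adjunction and Definition~\ref{def:interval}(1). So the second functor is essentially surjective and full. Since isomorphisms lift uniquely along $\varepsilon$, the former property makes $\varepsilon$ full and the latter makes it faithful.

(3) If $\Phi f$ is an equivalence, then by (1) and (2) so is $\K(P,f) \simeq \h(f^P)$, for every poset $P$. Hence $f$ is a Dwyer--Kan equivalence.

(4) Weak pullbacks are preserved by adjunction. For a square whose image is a weak pullback, take the factorization through a weak pullback in $\K$. It is inverted by $\Phi$ by Lemma~\ref{lem:unique}, so it is an equivalence by (3). The claims on fibrations follow from (1) and (F4).

(5) The $2$-cell can be represented by a morphism into $B^\I$, where $B$ is the codomain of $f$. Apply $\Phi$ and use (1). If $a$ is initial in $A$, we thus get a transformation $\cst a \Rightarrow \id_{\Phi A}$. Its component at $a$ is invertible since $a$ is initial in $\h\Phi A$. By the dual of (F6), $a$ is initial in $\Phi A$.

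(6) Every element of $\Psi X$ is isomorphic to a vertex, which gives the first claim. For a poset $Q$, a morphism $\Psi X \to Q$ amounts to a monotone map $\sd X \to Q$ that collapses the marked relations. Such a map is of the form $(F,\sigma) \mapsto f(\sigma(\max F))$ for a unique function $f$ on vertices that is monotone along edges, i.e., for a unique $f: X \to \Nv Q$. So $\eta_Q$ is an equivalence by the Yoneda Lemma.
\end{proof}

In particular, the left fibrations of $\K$ are stable under weak pullback and reflect invertibility of arrows.

\section{The characterization theorem}\label{sec:char}

\subsection{Realization of left fibrations}

It is not obvious from the axioms that inverting all arrows of an object does not create new, non-invertible ones. We begin by excluding this.

\begin{lemma}[Realization of spaces]\label{lem:spaces}
If $Z$ is an $\infty$-groupoid, all arrows of $\Psi Z$ are invertible. Hence $TZ$ is an $\infty$-groupoid.
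\end{lemma}

\begin{proof}
By (F3) and Theorem~\ref{thm:real}, there is a localization $\ell: P \to \Psi Z$ that inverts all arrows of a poset $P$. Fix an element $x$ of $\Psi Z$. Let $M$ be a weak pullback of $\ev_0: (\Psi Z)^\I \to \Psi Z$ along $x$, and let $p: M \to \Psi Z$ be induced by $\ev_1$. Then $\Phi p$ is the projection from the coslice $(TZ)_{x/}$. So $p$ is a left fibration, and $\h M$ has an initial object.

By (A6), a weak pullback $\ell': E \to M$ of $\ell$ along $p$ is a localization. It inverts all arrows of $E$, since $p$ reflects invertibility. So there is a morphism $E \to \I$ with value $1$ at exactly those $e$ for which $\ell' e$ is initial in $\h M$. It inverts all arrows, so it descends to $M \to \I$. As $\ell'$ is surjective, the latter has value $1$ at exactly the initial objects of $\h M$. By monotonicity it is constant. Thus every arrow out of $x$ is isomorphic in the coslice to $\id_x$, and so is invertible.
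\end{proof}

\begin{lemma}[Realization and sieves]\label{lem:sieves}
Let $X \to B$ be a functor from an $\io$-category to a poset, and let $C \subseteq B$ be a sieve or a cosieve. Then $\Psi(X_C) \to (\Psi X)_C$ is a localization, where the subscripts denote the full inclusions on the elements over $C$.
\end{lemma}

\begin{proof}
Choose a localization $P \to X$ with $P$ a poset. Then $P_C \to X_C$ is a localization, by (A6) for $\Q$. So $P_C \to \Psi(X_C)$ and $P \to \Psi X$ are localizations by Theorem~\ref{thm:real}. By Lemma~\ref{lem:compr}(\ref{it:sieve-loc}), so is $P_C \to (\Psi X)_C$. Conclude by Lemma~\ref{lem:formal}(3).
\end{proof}

\begin{proposition}[Left fibrations over posets]\label{prop:lfib}
Let $B$ be a poset and $Y \to B$ a left fibration of $\io$-categories. Then $\Psi Y \to B$ is a left fibration. The fiber of $TY \to TB \simeq B$ over $b$ is $T(Y_b)$, and $\eta_Y$ restricts to $\eta_{Y_b}$ on it. The transport maps of $TY$ are obtained by applying $T$ to those of $Y$.
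\end{proposition}

\begin{proof}
Put $E := \Psi Y$. By Lemma~\ref{lem:sieves}, $\Psi(Y_{\le b}) \to E_{\le b}$ is a localization. Since $\{b\}$ is a cosieve in $B_{\le b}$, both morphisms in
\[ \Psi(Y_b) \longrightarrow (\Psi(Y_{\le b}))_b \longrightarrow E_b \]
are localizations, by Lemmas~\ref{lem:sieves} and~\ref{lem:compr}(\ref{it:sieve-loc}). By Lemmas~\ref{lem:spaces} and~\ref{lem:formal}(\ref{it:gpd-loc}), the first is an equivalence, and then so is the second. Since $\Phi$ preserves weak pullbacks, $T(Y_b) \to TY$ is the inclusion of the fiber over $b$. The claim on units is naturality of $\eta$.

Transport in $Y$ gives a functor $r: Y_{\le b} \to Y_b$ and a transformation $\id \Rightarrow ir$, where $i$ is the inclusion. Realize these data. The morphism $\Psi r$ inverts all arrows, so it descends to $\bar r: E_{\le b} \to E_b$. The $2$-cell descends to $\id \Rightarrow \bar\imath\bar r$, where $\bar\imath$ is the inclusion of $E_b$. Applying $\Phi$, we get a transformation $\alpha: \id \Rightarrow R$ on $(TY)_{\le b}$, where $R$ takes values in the fiber over $b$.

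This fiber is an $\infty$-groupoid, so $R\alpha$ is invertible, as are the components of $\alpha$ at objects of the fiber. By (F6), $R$ is a reflection onto the fiber. For $e$ over $a \le b$, the space of lifts of $a \le b$ with source $e$ is thus the coslice of the fiber under $Re$, which is contractible. So $TY \to B$ is a left fibration by (F4), and hence so is $E \to B$. The transport along $a \le b$ is the restriction of $R$ to the fiber over $a$, which is $T(r|_{Y_a})$.
\end{proof}

\subsection{Mapping spaces}

\begin{proposition}[The unit on mapping spaces]\label{prop:homs}
Let $x,y$ be objects of an $\io$-category $X$, and put $Z := \Map_X(x,y)$. Then the map $Z \to \Map_{TX}(\eta x,\eta y)$ induced by $\eta_X$ is equivalent to $\eta_Z: Z \to TZ$.
\end{proposition}

\begin{proof}
Let $Y := X_{x/} \to X$. Choose a localization $\gamma: B \to X$ with $B$ a poset, and let $W$ be the set of relations it inverts. Let $Y_B \to B$ be the pullback of $Y$. By (A6) for $\Q$ and conservativity of left fibrations, $\gamma': Y_B \to Y$ is the localization at the arrows over $W$. By Proposition~\ref{prop:lfib}, $E := \Psi(Y_B) \to B$ is a left fibration, and the relations in $W$ act invertibly on the fibers of $\Phi E$.

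\emph{Step 1: Descent of $E$ to $\Psi X$.} By (A8), $E$ is a weak pullback of a univalent left fibration $q: S_\bullet \to S$ along some $f: B \to S$. Let $w: \I \to B$ be in $W$. The image under $\Phi$ of a weak pullback of $q$ along $fw$ is the pullback of $\Phi E$ along $w$. This is a right fibration by (F4). Since $\Phi$ reflects right fibrations, univalence says that $f$ inverts $w$.

Now $\Psi\gamma$ is the localization at $W$, so $f \cong f' \circ \Psi\gamma$ for some $f': \Psi X \to S$. Let $E'$ be a weak pullback of $q$ along $f'$. By its weak universal property, the square defining $E$ factors as
\[\begin{tikzcd}
E \ar[r,"e"] \ar[d] & E' \ar[r] \ar[d,"p'"] & S_\bullet \ar[d,"q"] \\
B \ar[r,"\Psi\gamma"'] & \Psi X \ar[r,"f'"'] & S.
\end{tikzcd}\]
After applying $\Phi$, the outer and the right square are pullbacks in $\Cati$, hence so is the left one. Thus the left square is a weak pullback. Since $p'$ is a left fibration, $e$ is a localization by (A6).

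\emph{Step 2: The object $E'$ has an initial element.} As $p'$ reflects invertibility, $e$ inverts the arrows over $W$. So it factors through the localization $\Psi\gamma': E \to \Psi Y$, and $\Psi Y \to E'$ is a localization by Lemma~\ref{lem:formal}(3). The object $\id_x$ is initial in $Y$. Realizing the homotopy from the constant functor at $\id_x$ to $\id_Y$ shows that it is also initial in $\Psi Y$. Its image in $E'$ is then initial by Lemma~\ref{lem:formal}(2), and remains so in $\Phi E'$ by Proposition~\ref{prop:phi}(\ref{it:init}).

\emph{Step 3: Comparison of fibers.} In $\Cati$ we now have a diagram
\[\begin{tikzcd}
Y_B \ar[r,"\eta"] \ar[d] & T(Y_B) \ar[r,"\Phi e"] \ar[d] & \Phi E' \ar[d,"\Phi p'"] \\
B \ar[r,"\simeq"'] & TB \ar[r,"T\gamma"'] & TX
\end{tikzcd}\]
whose right square is a pullback and whose bottom composite is isomorphic to $\eta_X\gamma$. Choose $b \in B$ with $\gamma b \simeq y$. The fiber of $Y_B$ over $b$ is $Z$. By Proposition~\ref{prop:lfib}, the map that the rectangle induces on this fiber is equivalent to $\eta_Z$.

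The top composite inverts the arrows over $W$. As $\gamma'$ is the localization at these arrows, the top composite and the homotopy filling the rectangle descend along $\gamma'$. So the rectangle is also the pasting
\[\begin{tikzcd}
Y_B \ar[r,"\gamma'"] \ar[d] & X_{x/} \ar[r,"t"] \ar[d] & \Phi E' \ar[d,"\Phi p'"] \\
B \ar[r,"\gamma"'] & X \ar[r,"\eta_X"'] & TX
\end{tikzcd}\]
of a pullback with a square on the right. Hence $t$ induces on the fiber over $y$ a map equivalent to $\eta_Z$. By Step~2, $t(\id_x)$ is initial. So by (F4) we can identify $\Phi E'$ with $(TX)_{\eta x/}$, and by the Yoneda Lemma this identifies $t$ with the functor induced by $\eta_X$. On the fiber over $y$, the latter is the map $Z \to \Map_{TX}(\eta x,\eta y)$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}[Characterization of the $2$-category of $\io$-categories]\label{thm:main}
For a $2$-category $\K$, the following are equivalent:
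\begin{enumerate}
\item $\K$ is locally small, has small coproducts, and satisfies \textup{(A1)--(A8)}.
\item $\K$ is biequivalent to the homotopy $2$-category $\Q$ of small $\io$-categories.
\end{enumerate}
\end{theorem}

\begin{proof}
\leavevmode
\begin{description}
\item[$2 \implies 1$] This is Proposition~\ref{prop:standard}.
\item[$1 \implies 2$] We claim that for every $\infty$-groupoid $Z$ and every $n \ge 0$ the map of spaces $\eta_Z: Z \to TZ$ is $n$-connective. Here, $0$-connective means surjective on $\pi_0$, and a map is $(n+1)$-connective if and only if it is $0$-connective and induces $n$-connective maps on all path spaces. The case $n=0$ is Proposition~\ref{prop:phi}(\ref{it:unit}). The induction step, for all $Z$ simultaneously, is Proposition~\ref{prop:homs}. By Whitehead's theorem, $\eta_Z$ is an equivalence.

For an arbitrary $X$, the same two results now show that $\eta_X$ is essentially surjective and fully faithful. So the unit of $\Psi \dashv \Phi$ is invertible. By a triangle identity and Proposition~\ref{prop:phi}(\ref{it:cons}), the counit is invertible too. Thus $\Phi: \K^{\cong} \to \Q^{\cong}$ is a biequivalence. By Proposition~\ref{prop:phi}(\ref{it:h}) and Lemma~\ref{lem:cells}, $\K$ and $\Q$ are biequivalent. \qedhere
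\end{description}
\end{proof}

\section{Two-sided cartesian fibrations in a model}\label{sec:two-sided}

The Chevalley criteria of~\cite{RV,BW,Wei} make sense in any model. For $p: E \to B$, let $p \downarrow B$ be a weak pullback of $\ev_0: B^\I \to B$ along $p$. Then $p$ is \emph{cocartesian} if the comparison $E^\I \to p \downarrow B$ has a left adjoint with invertible unit. The values of this adjoint on elements are the cocartesian arrows. \emph{Cartesian} morphisms are defined dually. A span $\xi: A \leftarrow E \to B :\pi$ is \emph{two-sided cartesian} if $\xi$ is cocartesian, $\pi$ is cartesian, each inverts the distinguished arrows of the other, and the canonical arrows $u_!v^*e \to v^*u_!e$ between the two transports are invertible~\cite[Section~4.3]{Wei}. By Lemma~\ref{lem:unique}, these notions are invariant under biequivalence.

Our axioms mention neither opposites nor cocartesian fibrations, and (A8) concerns only one variance. All of these are nevertheless determined.

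\begin{corollary}[Duality and two-sided straightening]
Let $\K$ be a model.
\begin{enumerate}
\item $\K$ is biequivalent to the homotopy $2$-category of an $\infty$-cosmos.
\item There is a biequivalence $(-)^{\mathrm{op}}: \K^{\mathrm{co}} \to \K$. In particular, the dual of \textup{(A8)} holds for right fibrations.
\item Equivalence classes of two-sided cartesian spans from $A$ to $B$ correspond bijectively to isomorphism classes of functors $\Phi A \times (\Phi B)^{\mathrm{op}} \to \Cati$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main} we may assume $\K = \Q$. Then (1) and (2) are standard~\cite{RV}, and (3) is the straightening theorem for two-sided fibrations, called orthofibrations in~\cite{HHLN}.
\end{proof}

\section{Conclusion}

We have characterized the $2$-category of $\io$-categories by eight first-order axioms and two size conditions. One may therefore \emph{define} an $\io$-category to be an object of a model. In this axiomatization, what separates higher from ordinary category theory is a single statement about left fibrations.

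Two questions are not addressed here. First, (A3), (A4), and (A7) are well-pointedness conditions that tie the result to the base $\io$-topos of spaces. It would be desirable to have a version for the categories internal to any $\io$-topos, which are the intended semantics of simplicial type theory. Second, we have not proved a completeness theorem within first-order logic. One may ask whether the size conditions can be traded for axiom schemes so that the resulting theory proves exactly those invariant sentences about $\Q$ that are theorems of ZFC.

\appendix

\section{Brown representability}\label{app:brown}

We include a proof of the variant of Brown's theorem that we need.

\begin{theorem}[Brown representability, {cf.~\cite{Arlin,NRS,Kaledin}}]\label{thm:brown}
Let $D$ be a functor from $\Cati^{\mathrm{op}}$ to the $(2,1)$-category of essentially small groupoids. Suppose that $D$ sends small coproducts to products, and that for every pushout the comparison functor to the iso-comma groupoid is smothering. Then there are $Y$ and $u \in D(Y)$ such that
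\[ u_X: \Pi_1\Map(X,Y) \to D(X), \qquad f \mapsto f^*u, \]
is an equivalence for all $X$.
\end{theorem}

\begin{proof}
An \emph{extension} of a pair $(Y,u)$ is a pair $(Y',u')$ with a functor $j: Y \to Y'$ and an isomorphism $j^*u' \cong u$. We have three constructions.
\begin{enumerate}
\item[(a)] Given a small family of objects $v_i \in D(X_i)$, there is an extension on $Y \amalg \coprod_i X_i$ that restricts to the $v_i$.
\item[(b)] Given a small family of functors $f_i,g_i: X_i \to Y$ and isomorphisms $\alpha_i: f_i^*u \cong g_i^*u$, let $Y'$ be the pushout of $Y \leftarrow \coprod_i (X_i \amalg X_i) \to \coprod_i X_i$. The data form an object of the iso-comma groupoid. So there is an extension $(Y',u')$ in which $\alpha_i$ is induced by the tautological isomorphism $jf_i \cong jg_i$.
\item[(c)] A sequence of extensions $(Y_n,u_n)$ has a compatible common extension on $\operatorname{colim}_n Y_n$. Indeed, this colimit is the pushout of a span of coproducts as in Example~\ref{ex:tel}.
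\end{enumerate}

Call $(Y,u)$ \emph{saturated} if $u_C$ is essentially surjective and full for all compact objects $C$ of $\Cati$. Every pair has a saturated extension. To construct it, apply (a) to all data with compact domain, of which there is only a set up to equivalence. Then apply (b) countably many times, each time to all data with compact domain, and finish with (c).

Next, if $u_{X \times S^1}$ is full, then $u_X$ is faithful. For let $\omega$ be a loop at $f$ in $\Map(X,Y)$ that induces the identity of $f^*u$. Regard $\omega$ and the constant loop as functors $X \times S^1 \to Y$. Since $X \times S^1 = X \amalg_{X \amalg X} X$, the two resulting objects of $D(X \times S^1)$ have isomorphic images in the iso-comma groupoid, and so are isomorphic. Hence $\omega$ is freely homotopic to a constant loop, so it is trivial.

For a saturated pair, $u_C$ is thus an equivalence for all compact $C$. Let $j$ be an extension between saturated pairs, and consider $\Map(\Delta^1,j)$. Taking $C = \Delta^1$ shows that this map is bijective on $\pi_0$ and on all fundamental groups. Taking $C = \Delta^1 \times S^m$ shows that it is bijective on the $\pi_1$-orbits of $\pi_m$, and hence on $\pi_m$. So it is an equivalence, and therefore $j$ is an equivalence.

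Finally, let $(Y,u)$ be saturated and $X$ arbitrary. Given $v \in D(X)$, apply (a) and pass to a saturated extension. The composite extension is an equivalence, so $v$ lies in the essential image of $u_X$. The same argument with (b) shows that $u_X$ is full. As this holds for all $X$, the functors $u_X$ are also faithful.
\end{proof}

\section{Recovering the \texorpdfstring{$2$}{2}-cells}

\begin{lemma}[$2$-cells from exponentials]\label{lem:cells}
Let $\K$ and $\mathcal L$ be cartesian closed $2$-categories. Let $F: \K^{\cong} \to \mathcal L^{\cong}$ be a biequivalence such that $\h F$ and $\h$ are pseudonaturally equivalent as pseudofunctors from $\K^{\cong}$ to categories. Then there is a biequivalence $\K \to \mathcal L$ that agrees with $F$ on objects.
\end{lemma}

\begin{proof}
The objects $B^A$, the morphisms $C^B \times B^A \to C^A$ and $1 \to A^A$, and the invertible associativity and unit cells form a bicategory enriched in the cartesian monoidal $(2,1)$-category $\K^{\cong}$, in the sense of~\cite{GS}. These data are determined by the universal properties of products and exponentials in $\K^{\cong}$. So $F$ carries them, up to equivalence, to the corresponding data for $\mathcal L$.

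Change of enrichment along the product-preserving pseudofunctor $\h$ gives back $\K$, since $\h(B^A) \simeq \K(A,B)$ compatibly with composition. Likewise, change of enrichment along $\h F$ gives the bicategory with hom-categories $\mathcal L(FA,FB)$, which is biequivalent to $\mathcal L$. A pseudonatural equivalence between product-preserving pseudofunctors is automatically monoidal. So the two resulting bicategories are biequivalent.
\end{proof}

\end{document}
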